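\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\title{Quasi-isometries of nilpotent groups with a large two-step subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{conjecture}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\cE}{\mathcal{E}}
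\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Pol}{Pol}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
It is conjectured that quasi-isometric simply connected nilpotent Lie groups are isomorphic. We prove this whenever one of the two groups has class at least six and contains a two-step normal subgroup of codimension one. We also allow a two-step normal subgroup $N$ of any codimension, provided that the quotient is abelian and acts with sufficiently long Jordan blocks. The main step is to show that, modulo $N$, every quasi-isometry lies at bounded distance from a homomorphism; this holds for subgroups $N$ of any class. We then draw some consequences. In particular, every central extension of a jet group of order at least three is determined by its quasi-isometry class, and so is every central product of a model filiform group of class at least five with a two-step group.
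\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We do two things in this paper. First, we settle the quasi-isometric classification problem for a family of nilpotent Lie groups that is defined by the presence of a large two-step normal subgroup. Second, we describe an arbitrary quasi-isometry onto such a group, modulo that subgroup, up to bounded error. The second result is the main ingredient of the first. We do not settle the classification problem for all nilpotent groups.

Here is an informal account of the argument. Rescaling a quasi-isometry describes it up to a sublinear error, and this is too coarse to detect the lower-order terms of the Lie bracket. We improve the error in stages. Rescaling different generators at different rates gives an error $O(r^{1-\delta})$ at scale $r$. Next, we build from the quasi-isometry a function that is almost constant along some generators and almost quadratic along the others. Such a function is almost a polynomial, and this lets us lower the exponent repeatedly until the error is bounded. The remaining freedom lies in a two-step group, where it can be removed by averaging.

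\subsection{The classification problem}
All Lie groups in this paper are connected, simply connected and nilpotent, and carry left-invariant geodesic metrics. We write $\h_1=\h$, $\h_{j+1}=[\h,\h_j]$ for the lower central series of a Lie algebra $\h$, and use the same notation for groups. Thus $\n_2=[\n,\n]$ for an ideal $\n$, and $\n$ is \emph{two-step} if $\n_3=0$. Call $H$ \emph{rigid} if every nilpotent Lie group quasi-isometric to $H$ is isomorphic to $H$.

\begin{conjecture}[see {\cite[Conjecture 19.114]{cornulier}}]\label{conj}
Every nilpotent Lie group is rigid.
\end{conjecture}

Pansu \cite{pansu83,pansu89} showed that the graded Lie algebra $\gr\h=\bigoplus_j\h_j/\h_{j+1}$ is a quasi-isometry invariant, which proves the conjecture for two-step groups. Shalom \cite{shalom} showed that the Betti numbers are invariant, and Sauer \cite{sauer} that the real cohomology algebra is; see \cite{gk,ay} for groups without lattices and \cite{mst} for a recent refinement. Llosa Isenrich, Pallier and Tessera \cite{lipt}, and then Garc\'ia-Mej\'ia, Llosa Isenrich and Pallier \cite{glp}, used Dehn functions to distinguish central products of filiform groups from their graded groups. These results separate two groups by means of an invariant. In the cases treated here we instead construct an isomorphism from the quasi-isometry. Our simplest statement is the following.

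\begin{theorem}\label{thm:codim.one}
Let $H$ be a nilpotent Lie group of class at least $6$ with a two-step normal subgroup of codimension one. Then $H$ is rigid.
\end{theorem}

To state the general version we need a definition.

\begin{definition}[Admissible ideal]\label{def:adm}
A proper ideal $\n$ of $\h$ containing $\h_2$ is \emph{admissible} if there is an integer $c\ge1$ such that $\n$ has class at most $c$ and one of the following holds.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item For every $x\in\h\setminus\n$ we have $(\ad x)^{c+1}\n\not\subset\n_2+\h_{c+3}$.
\item The ideal $\n$ has codimension one, the class of $\h$ exceeds $2c$, and $(\ad x)^2\n\not\subset\n_2$ for $x\in\h\setminus\n$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:rigid}
If the Lie algebra of $H$ has an admissible two-step ideal then $H$ is rigid.
\end{theorem}

We do not assume that $H$ is graded or that it has a lattice, and we assume nothing about the other nilpotent group.

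\begin{remark}
A recent preprint of Das \cite{das} announces Conjecture \ref{conj} for groups with lattices, as a consequence of the assertion that integrably measure equivalent torsion-free nilpotent groups have isomorphic Mal'cev completions. That assertion is incompatible with the theorem of Delabie, Llosa Isenrich and Tessera \cite[Theorem 1.4]{dlt} that nilpotent groups with isomorphic graded groups are $L^p$ orbit equivalent for some $p>1$. We therefore regard the conjecture as open, and make no use of \cite{das}.
\end{remark}

\subsection{The structure of quasi-isometries}
The result behind Theorem \ref{thm:rigid} does not require $\n$ to be two-step.

\begin{theorem}\label{thm:bounded}
Let $F:G\to H$ be a quasi-isometry between nilpotent Lie groups, let $\n$ be an admissible ideal of $\h$, and put $N=\exp\n$. Then the composition of $F$ with the projection $H\to H/N$ is at bounded distance from a surjective homomorphism $\xi:G\to H/N$. Moreover, if $M=\ker\xi$ then $G/M_3\cong H/N_3$.
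\end{theorem}

\begin{remark}
Some hypothesis on $\n$ is needed. Area-preserving bi-Lipschitz diffeomorphisms of the plane lift to quasi-isometries of the Heisenberg group, and so the first conclusion fails for every proper ideal containing the centre of that group.
\end{remark}

\begin{remark}
The closest precedent that we know is Xie's description of the quasiconformal self-maps of model filiform groups \cite{xie}, which Dymarz and Xie \cite{dx} combined with an averaging argument to conjugate uniform groups of such maps. Those maps preserve the horizontal distribution of a graded group exactly. In our setting the groups need not be graded, and horizontality holds only up to errors as large as the terms that we want to recover.
\end{remark}

\subsection{Further consequences}
Write $\Pol_k(\R^n)$ for the space of polynomials of degree at most $k$ on $\R^n$. The \emph{jet group} of order $k$ is $J^k(\R^n)=\R^n\ltimes\Pol_k(\R^n)$, with $\R^n$ acting by translation. The \emph{model filiform group} of dimension $p$ and class $p-1$ is $L_p=J^{p-2}(\R)$. We prove the following statements in Section \ref{sec:cor}.

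\begin{corollary}\label{cor:central}
Let $J$ be the direct product of a vector group and one or more jet groups of order at least $3$. Then every central extension of $J$ is rigid. In particular, every central product of one or more groups $L_p$ with $p\ge6$ and an arbitrary two-step group is rigid.
\end{corollary}

This applies to the central products $L_p\times_ZL_q$ of \cite{lipt} when $p\ge6$ and either $q=3$ or $q\ge6$. The next corollary indicates how varied the groups covered by Theorem \ref{thm:rigid} are.

\begin{corollary}\label{cor:retract}
Every nilpotent Lie group whose commutator subgroup is two-step is a retract of a rigid group.
\end{corollary}

\begin{corollary}\label{cor:lattice}
Let $H$ be as in Theorem \ref{thm:codim.one} or Theorem \ref{thm:rigid}. Then every finitely generated group quasi-isometric to $H$ has a finite-index subgroup isomorphic to a lattice in $H$.
\end{corollary}

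\section{Quasi-isometries of nilpotent groups}

\subsection{Notation and standard facts}\label{subsec:notation}
Until the end of Section \ref{sec:conclusion} we fix $F:G\to H$ and $\n$ as in Theorem \ref{thm:bounded}. Constants implied by $\ll$ and $O(\cdot)$ may depend on these data, but never on a base point or a scale.

In both cases of Definition \ref{def:adm} we have
\begin{equation}\label{eq:nd}
(\ad x)^2\n\not\subset\n_2+\h_4\qquad\text{for all }x\in\h\setminus\n.
\end{equation}
In case (a) this is seen by applying $(\ad x)^{c-1}$. In case (b) we have $\h_4=(\ad x)^3\n$ modulo $\n_2$, so it follows from the nilpotency of $\ad x$.

Let $s\ge3$ be the class of $\h$. Choose a linear complement $V$ to $\h_2$, put $K=V\cap\n$, and write $V=E\oplus K$. Thus $\n=K+\h_2$ and $H/N\cong E$. Fix bases $\cE$ of $E$ and $\cK$ of $K$, and declare their union orthonormal. Let $\p$ be the free $s$-step nilpotent Lie algebra on $V$, let $P$ be its group, and let $\delta_r$ be the automorphism that multiplies $V$ by $r$.

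There is a natural surjection $\p\to\h$. By Pansu's theorem there is a graded isomorphism $\gr\h\to\gr\g$, and lifting its first layer gives a surjection $\p\to\g$. The kernels $\rr_H$ and $\rr_G$ of these surjections have the same ideal $\rr$ of lowest-degree terms. Thus $\p/\rr=\gr\h$, and
\begin{equation}\label{eq:grass}
\delta_r^{-1}\rr_G\text{ and }\delta_r^{-1}\rr_H\text{ are within $O(1/r)$ of $\rr$ in the Grassmannian of $\p$.}
\end{equation}

We give $P$ and its quotients the Carnot--Carath\'eodory metrics defined by $V$. On each quotient with abelianisation $V$ we write $\pi=\pi_E+\pi_K$ for the homomorphism onto $E\oplus K$, and also for its differential. We abbreviate $\exp(tv)$ to $v^t$. If $y\in G$ and $g\in P$ then $yg$ means the product of $y$ with the image of $g$. Lie algebra elements act on functions as left-invariant vector fields.

We use three known results.
\begin{enumerate}
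\renewcommand{\labelenumi}{(F\arabic{enumi})}
\item There is a constant $m$ such that every $g\in P$ is a product of at most $m$ elements $v^t$ with $v\in\cE\cup\cK$ and $|t|\le m\,d(1,g)$ \cite[Lemma 1.40]{fs}. The same holds for the free nilpotent group on $K$, with $v\in\cK$.
\item A bi-Lipschitz self-map of a Carnot group is differentiable almost everywhere, and its differentials are graded automorphisms \cite{pansu89}.
\item The distance between the endpoints of a Lipschitz horizontal path in $P$ is at most a constant times $\sup(\sum_i|z(t_{i+1})-z(t_i)|^{3/2})^{2/3}$, where $z$ is the projection of the path to $V$ and the supremum is over all partitions. This is a case of Lyons's extension theorem; see \cite[Theorem 2.2.1]{lyons} or \cite[\S9.1]{fv}.
\end{enumerate}
If $y_n\in G$ and $r_n\to\infty$ then, after both metrics are divided by $r_n$, the maps $g\mapsto F(y_n)^{-1}F(y_ng)$ subconverge to a bi-Lipschitz homeomorphism of $P/\exp\rr$ \cite{pansu83}. We call it a \emph{blow-down} of $F$.

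Call a smooth map $F$ \emph{tame} if the function $\theta=F^{-1}dF:G\to\Hom(\g,\h)$ and all of its left-invariant derivatives are bounded. Every quasi-isometry is at bounded distance from a tame one. Indeed, take a partition of unity $(\rho_i)$ with uniformly bounded derivatives, supported in balls of fixed radius about the points $y_i$ of a net. Replace $F(y)$ by the solution $b$ of $\sum_i\rho_i(y)\log(b^{-1}F(y_i))=0$, as in \cite{bk}. Solving modulo successive terms of the lower central series shows that $b$ is unique, commutes with left translations, and is polynomial in the data. We assume from now on that $F$ and a chosen quasi-inverse $F'$ are tame.

\subsection{The mean derivative}\label{subsec:mean}
Let $\Omega$ be the closure of the set of left translates of $\theta$ in $C^\infty(G,\Hom(\g,\h))$. This is a compact $G$-space, so by amenability it carries an ergodic invariant probability measure $\nu$. Define
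\[
\bar\theta=\int_\Omega\theta'(1)\,d\nu(\theta')\in\Hom(\g,\h).
\]
This is the construction used by Antonelli and Young \cite{ay}. Versions of the next lemma appear in \cite{cantrell,mst}.

\begin{lemma}\label{lem:mean}
The map $\pi\bar\theta:V\to V$ is the first layer of a graded automorphism of $\gr\h$.
\end{lemma}
\begin{proof}
Let $\chi\in C_c(P)$. The measures $(\delta_r)_*(\chi\,dg)$ are asymptotically translation invariant, so the mean ergodic theorem gives $\int\chi(g)\theta'(\delta_rg)\,dg\to\bar\theta\int\chi$ in $L^2(\nu)$. Hence there are $\theta'\in\Omega$ and $r_n\to\infty$ for which this convergence holds for a countable dense set of $\chi$.

Now $\theta'$ is the derivative of a limit of normalised translates of $F$, which is again a quasi-isometry. Let $\Psi$ be a blow-down of that limit at the base point $1$, along a subsequence of $(r_n)$. For $v\in V$ we have $v(\pi\Psi)=\pi\bar\theta(v)$ in the sense of distributions, and so almost everywhere. The lemma follows from (F2).
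\end{proof}

\section{Quasi-isometries almost preserve the directions of $N$}\label{sec:wander}

In this section we obtain a first power saving.

\begin{prop}\label{prop:wander}
There is $\delta>0$ such that $|\pi_EF(yk^t)-\pi_EF(y)|\ll t^{1-\delta}$ for all $y\in G$, $k\in\cK$ and $t\ge1$.
\end{prop}

We rescale $E$ and $K$ at different rates, so we must first understand the groups that arise in the limit. Let $\Lambda_\lambda$ be the automorphism of $\p$ that fixes $E$ and multiplies $K$ by $\lambda$.

\begin{lemma}\label{lem:limit}
Suppose that $\inf_n\lambda_n>0$ and that $\Lambda_{\lambda_n}^{-1}\rr$ converges to $\rr'$. Then $S=P/\exp\rr'$ is a Carnot group of class $s$ with first layer $V$, and its graded automorphisms preserve $K$. If $\Psi$ is a bi-Lipschitz self-map of $S$ then $\pi_E\Psi$ is constant on every line $t\mapsto yk^t$ with $k\in K$.
\end{lemma}
\begin{proof}
The ideal $\rr'$ is graded and has the same dimension as $\rr$ in each degree, which gives the first assertion. Let $\ii$ be the ideal of $\p$ generated by $K$. Then $\ii_2$ is spanned by the brackets with at least two entries from $K$. The ideal $\ii_{c+1}$ is graded, is invariant under every $\Lambda_\lambda$, and lies in $\rr_H$. It therefore lies in $\rr$ and in $\rr'$.

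It follows that $K$ generates an ideal of class at most $c$ in $\p/\rr'$, and so does the image $K'$ of $K$ under a graded automorphism. Suppose that $K'\ne K$. In case (b) of Definition \ref{def:adm} we then have $K+K'=V$. By Fitting's theorem $S$ has class at most $2c$, a contradiction.

In case (a), choose $e+k\in K'$ with $0\ne e\in E$ and $k\in K$. Let $k'\in K$ and put $b=(\ad e)^{c+1}k'$. The element $(\ad(e+k))^{c+1}k'$ lies in $\rr'$ and is congruent to $b$ modulo $\ii_2$. We claim that $b\in\rr+\ii_2$. If a subsequence of $(\lambda_n)$ has a finite limit $\lambda$, this follows by applying $\Lambda_\lambda$. Otherwise $\rr'$ is spanned by the terms of lowest degree in $K$ of the elements of $\rr$. It is then graded by the degree in $K$, so it contains $b$, and $b$ is either zero or the lowest such term of an element of $\rr$. This proves the claim.

The elements of $\rr$ of degree $c+2$ map into $\h_{c+3}$. Hence $(\ad e)^{c+1}K\subset\n_2+\h_{c+3}$, which contradicts (a) because $\n=K+\h_2$.

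Finally, (F2) now gives $k(\pi_E\Psi)=0$ almost everywhere for each $k\in K$. The last assertion follows by Fubini's theorem and continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wander}]
Let $w(T)-1$ be the supremum of $|\pi_EF(yk^t)-\pi_EF(y)|$, and of the same quantity for $F'$, over all $y$, all $k\in\cK$ and all $t\in[0,T]$. The function $w$ is non-decreasing and Lipschitz.

Suppose that the proposition fails, and take $\eps_n\to0$ with $0<\eps_n\le1/3$. Each function $w(t)/t^{1-\eps_n}$ is unbounded on $[1,\infty)$, so there is $T_n\ge n$ at which it attains its maximum over $[1,T_n]$. Put $r_n=w(T_n)$ and $\lambda_n=T_n/r_n$. Then
\begin{equation}\label{eq:peak}
w(t)\le r_n(t/T_n)^{1-\eps_n}\quad(1\le t\le T_n),\qquad r_n\ge T_n^{1-\eps_n},\qquad1\ll\lambda_n\le r_n^{o(1)}.
\end{equation}

Put $A_n=\delta_{r_n}\Lambda_{\lambda_n}$. Let $G_n$ and $H_n$ be $G$ and $H$ with the metrics for which $r_n\cE\cup T_n\cK$ is orthonormal. Via $A_n$, these are the quotients of $P$ by $A_n^{-1}\rr_G$ and $A_n^{-1}\rr_H$. Pass to a subsequence along which $\Lambda_{\lambda_n}^{-1}\rr$ has a limit $\rr'$. Since $\Lambda_{\lambda_n}$ and its inverse have norm $r_n^{o(1)}$, it follows from \eqref{eq:grass} that $A_n^{-1}\rr_G$ and $A_n^{-1}\rr_H$ also tend to $\rr'$. Hence the metrics of $G_n$ and $H_n$, pulled back to $P$, converge locally uniformly to that of the group $S$ of Lemma \ref{lem:limit}.

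We claim that for $v\in\cE\cup\cK$ and $0\le t\le1$ we have, uniformly in $y$,
\begin{equation}\label{eq:equi}
d_{H_n}\bigl(F(y),F(yA_n(v^t))\bigr)\ll t^{1-\eps_n}+o(1).
\end{equation}
Write $A_n(v^t)=v^\ell$. Join the successive points $F(y),F(yv),F(yv^2),\ldots,F(yv^\ell)$ by horizontal paths of bounded speed in $H$, each run in unit time. Let $z$ be the projection of the resulting path to $V$, with its $E$-component divided by $r_n$ and its $K$-component by $T_n$.

If $v\in\cE$ then $z$ has length $\ll(\ell+1)/r_n=t+o(1)$, which gives \eqref{eq:equi}. If $v\in\cK$ then \eqref{eq:peak} shows that $z$ moves by $\ll(\tau/T_n)^{1-\eps_n}$ in any time interval of length $\tau$. Since $\frac32(1-\eps_n)\ge1$, in this case \eqref{eq:equi} follows from (F3).

By (F1), points of $G_n$ at distance $\rho\le1/m$ have images at distance $\ll\rho^{1-\eps_n}+o(1)$. The same holds for $F'$, and the compositions of $F$ and $F'$ move points by $O(1/r_n)$ in the rescaled metrics. For any choice of base points, the Arzel\`a--Ascoli argument therefore produces mutually inverse limits $\Psi,\Psi':S\to S$. They are Lipschitz on small scales, and hence Lipschitz, since $S$ is geodesic.

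Choose the base points so as to attain the supremum in $w(T_n)$ to within $1$. Then one of $\pi_E\Psi$ and $\pi_E\Psi'$ changes by a vector of norm $1$ along a segment in a direction $k\in\cK$. This contradicts Lemma \ref{lem:limit}.
\end{proof}

\section{Quasi-isometries are almost linear modulo $N$}\label{sec:linear}

We now extend the power saving to the remaining generators.

\begin{prop}\label{prop:linear}
There are $\delta>0$ and a surjective linear map $\xi:V\to E$ with kernel $K$ such that the function $f=\pi_EF-\xi\pi$ satisfies $|f(yv^t)-f(y)|\ll t^{1-\delta}$ for all $y\in G$, $v\in\cE\cup\cK$ and $t\ge1$.
\end{prop}

We need two lemmas. The first says that $F$ does not collapse the directions in $K$.

\begin{lemma}\label{lem:span}
There is a constant $C$ with the following property. Let $\eps>0$ and let $T$ be sufficiently large in terms of $\eps$. Then for every $y\in G$ and $k\in\cK$ there is a product $\omega\in P$ of at most $C$ elements $v^t$, with $v\in\cK$ and $|t|\le C$, such that
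\[
|\pi_KF(y\delta_T\omega)-\pi_KF(y)-Tk|\le\eps T.
\]
\end{lemma}
\begin{proof}
By compactness it suffices to find, for each blow-down $\Psi$, such a product $\omega$ with $\pi_K\Psi(\omega)=k$. The curve $t\mapsto\Psi^{-1}(k^t)$, $0\le t\le1$, is horizontal and has bounded length. By Lemma \ref{lem:limit} with $\lambda_n=1$, its velocity lies in $K$. Lift it to the free nilpotent group on $K$ and apply (F1) to the endpoint.
\end{proof}

The second is a quantitative form of Mautner's phenomenon \cite{mautner}. Let $I_E$ and $I_K$ be the normal subgroups of $P$ generated by $\exp E$ and $\exp K$.

\begin{lemma}\label{lem:mautner}
Let $0<\eta\le1$, and let $\varphi$ be a vector-valued function on $P$ such that
\[
|\varphi(ge^t)-\varphi(g)|\le|t|\quad(e\in\cE),\qquad|\varphi(gk^t)-\varphi(g)|\le\eta(1+|t|)\quad(k\in\cK)
\]
for all $g$ and $t$. Then $|\varphi(gu)-\varphi(g)|\ll\eta^{1/s}$ for all $g\in P$ and all $u$ in a fixed compact subset of $I_K$. The same holds with $E$ and $K$ interchanged.
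\end{lemma}
\begin{proof}
Using coordinates of the second kind on $I_K$, we may assume that $u=\exp(tb)$, where $t$ is bounded and $b$ is a bracket of $i\le s-1$ elements of $\cE$ and $j\ge1$ elements of $\cK$. Write $u$ as a product as in (F1). Apply the automorphism that multiplies $E$ by $\eps$ and $K$ by $\eps^{-i/j}$, where $0<\eps\le1$. This fixes $u$, and the new product shows that $|\varphi(gu)-\varphi(g)|\ll\eps+\eta\eps^{1-s}$. Take $\eps=\eta^{1/s}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Let $\delta<1$ be as in Proposition \ref{prop:wander}, and fix $\mu>1$ with $\mu(1-\delta)<1$. For large $r$ put $T=r^\mu$, and let $D_r$ be the automorphism of $P$ that multiplies $E$ by $r$ and $K$ by $T$. The number $\eta=\max(T^{1-\delta}/r,\,r/T)$ is a negative power of $r$. Fix $y\in G$, and define functions on $P$ by
\[
\varphi(g)=\frac{\pi_EF(yD_rg)-\pi_EF(y)}r,\qquad\kappa(g)=\frac{\pi_KF(yD_rg)-\pi_KF(y)}T.
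\]
Up to constant factors, Lemma \ref{lem:mautner} applies to $\varphi$, and it applies to $\kappa$ with $E$ and $K$ interchanged. Thus on bounded sets $\varphi$ is $I_K$-invariant and $\kappa$ is $I_E$-invariant, with errors $O(\eta^{1/s})$.

Let $B:V\times V\to\h_2/(\n_2+\h_3)$ be induced by the bracket, and note that $B(K,K)=0$. A word $W$ in the elements $v^t$, $v\in\cE\cup\cK$, defines a path starting at any $g\in P$. Let $J_W(g)$ be the integral of $B(\varphi,d\kappa)$ along this path. All words below have boundedly many letters and bounded exponents.

We first show that
\begin{equation}\label{eq:loop}
J_W(1)=O(\eta)\qquad\text{if $W=1$ in $P$.}
\end{equation}
Write $\log F=Y+Z$ with $Y\in V$ and $Z\in\h_2$. Modulo $\h_3$ we have $\theta=dY+dZ-\frac12[Y,dY]$. Since $\theta$ is bounded, the integral of $B(Y,dY)$ around the loop $yD_rW$ is $O(T)$. This integral equals
\[
2rTJ_W(1)+r^2\int_WB(\varphi,d\varphi).
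\]
A segment in a direction from $\cE$ contributes $O(1)$ to the last integral. On a segment in a direction from $\cK$, the function $\varphi$ is bounded, has oscillation $O(\eta)$ and has derivative $O(T/r)$, so the contribution is $O(1+\eta T/r)$. This proves \eqref{eq:loop}.

Let $e\in\cE$, also written $e$ when viewed in $P$, and put $\partial\varphi(g)=\varphi(ge)-\varphi(g)$. Let $\omega$ be a word as in Lemma \ref{lem:span}, and define $W_1=\omega e\omega^{-1}e^{-1}$ and $W_{j+1}=W_jeW_j^{-1}e^{-1}$. We claim that, for $g$ in a bounded subset of $I_E$,
\begin{equation}\label{eq:differences}
J_{W_j}(g)=(-1)^jB(\partial^j\varphi(g),\kappa(\omega))+O(\eta^{1/s}).
\end{equation}
Segments in the direction $e$ contribute $O(\eta)$. When $j=1$, the subwords $\omega$ and $\omega^{-1}$ contribute $B(\varphi(g),\kappa(\omega))$ and $-B(\varphi(ge),\kappa(\omega))$, up to the stated error. For the inductive step, note that $J_{W_{j+1}}(g)=J_{W_j}(g)-J_{W_j}(g')+O(\eta)$, where $g'=gW_jeW_j^{-1}$ lies in both $I_E$ and $geI_K$. This proves the claim.

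Since $W_s=1$ in $P$, equations \eqref{eq:loop} and \eqref{eq:differences} give $B(\partial^s\varphi(1),\kappa(\omega))=O(\eta^{1/s})$. By \eqref{eq:nd}, no non-zero $x\in E$ satisfies $B(x,K)=0$. By Lemma \ref{lem:span}, for large $r$ we can make $\kappa(\omega)$ as close as we wish to any element of $\cK$. It follows that $\partial^s\varphi(1)=O(\eta^{1/s})$.

We finish with Marchaud's argument \cite{marchaud}. Put $p(t)=\pi_EF(ye^t)$ and $\Delta_rp(t)=p(t+r)-p(t)$, and let $a_j(r)=\sup_{y,t}|\Delta_r^jp(t)|$. We have shown that $a_s(r)\ll r^{1-\delta'}$ for some $\delta'>0$ and all $r\ge1$. The identity $\Delta_{2r}^j=(2+\Delta_r)^j\Delta_r^j$ gives
\[
a_j(r)\le2^{-j}a_j(2r)+O(a_{j+1}(r)).
\]
Since $a_j(r)\ll r$, we may iterate this when $j\ge2$, and downward induction gives $a_2(r)\ll r^{1-\delta'}$.

The slopes $\Delta_rp/r$ and $\Delta_{2r}p/(2r)$ therefore differ by $O(r^{-\delta'})$. Summing over dyadic multiples of $r$ shows that $\xi(e)=\lim_{t\to\infty}p(t)/t$ exists and that $\Delta_rp=r\xi(e)+O(r^{1-\delta'})$. The limit does not depend on $y$, because $d(ye^t,y'e^t)=o(t)$.

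Extend $\xi$ linearly, with $\xi(K)=0$. Together with Proposition \ref{prop:wander} this gives the required estimate. By (F1), every blow-down $\Psi$ satisfies $\pi_E\Psi=\xi\pi$. Hence $\xi$ is surjective, and its kernel is $K$.
\end{proof}

\section{Polynomial approximation and bounded error}\label{sec:bounded}

This section contains the main step of the proof.

\begin{prop}\label{prop:bounded}
The function $f$ of Proposition \ref{prop:linear} is bounded.
\end{prop}

\subsection{Functions that are polynomial along generators}
Let $\cU$ be the enveloping algebra of $\p$. Let $\cP_d$ be the space of polynomials on $P$ of weighted degree at most $d$ in exponential coordinates. It is invariant under translations, left-invariant derivatives and graded automorphisms.

\begin{prop}\label{prop:poly}
There is an integer $d$ such that for every compact $C\subset P$ there is a compact $C'\subset P$ with the following property. Suppose that a smooth function $X$ on $P$ satisfies
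\[
kX=X_k\quad(k\in\cK),\qquad e^3X=X_{e,0}+eX_{e,1}+e^2X_{e,2}\quad(e\in\cE),
\]
where the smooth functions $X_k$ and $X_{e,j}$ are bounded by $R$ on $C'$. Then $|\int X\chi|\ll_CR\|\chi\|_{C^d}$ for every smooth $\chi$ that is supported in $C$ and orthogonal to $\cP_d$.
\end{prop}

Here, and for the rest of this section, powers of $e$ applied to a function denote derivatives. The algebraic input is the following lemma, whose proof is a standard argument on locally nilpotent elements; compare \cite{fernando}.

\begin{lemma}\label{lem:finite.type}
There is an integer $d_0$ such that every homogeneous element of $\cU$ of degree at least $d_0$ lies in the left ideal $\sum_{k\in\cK}\cU k+\sum_{e\in\cE}\cU e^3$.
\end{lemma}
\begin{proof}
The quotient of $\cU$ by this ideal is a graded cyclic module, and we must show that it is finite dimensional. Let $v\in\cE\cup\cK$. A power of $v$ kills the generator and $\ad v$ is locally nilpotent on $\cU$, so $v$ acts locally nilpotently on the module.

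Conjugating by the operator $\exp(tv)$ shows that the set of elements of $\p$ that act locally nilpotently is invariant under $\exp(t\ad v)$. Its linear span is thus invariant under each $\ad v$ and contains $V$, so it is all of $\p$. Choose a basis of $\p$ consisting of such elements and apply the Poincar\'e--Birkhoff--Witt theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Take $d=sd_0$, and let $C'$ be a coordinate cube containing $C$ in its interior. The ordinary moments of $\chi$ of order less than $d_0$ vanish. Repeated integration therefore gives $\chi=\sum_{|\alpha|=d_0}\partial^\alpha\chi_\alpha$, where $\chi_\alpha$ is supported in $C'$ and $\|\chi_\alpha\|_{C^d}\ll\|\chi\|_{C^d}$.

By homogeneity, each of the coordinate derivatives $\partial^\alpha$ is a combination, with polynomial coefficients, of homogeneous elements of $\cU$ of degrees between $d_0$ and $d$. Lemma \ref{lem:finite.type} thus expresses $\partial^\alpha X$ through derivatives of order at most $d$ of the functions $X_k$ and $X_{e,j}$. Now integrate by parts.
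\end{proof}

\subsection{Improving the exponents}
We regard $F$, $\theta$ and $f$ as functions on $P$. Given $\mu>1$, let $D_r$ again multiply $E$ by $r$ and $K$ by $r^\mu$. Say that $f$ has \emph{type} $(\mu,\gamma)$ if for every compact $C\subset P$ we have
\[
|f(yD_rg)-f(y)|\ll_Cr^\gamma\qquad(y\in P,\ g\in C,\ r\ge1).
\]

\begin{lemma}\label{lem:improve}
Suppose that $f$ has type $(\mu,\gamma)$, with $\mu>1$ and $0\le\gamma<1$. Let $\beta\ne0$ satisfy
\[
\max(2\gamma-1,\,2-\mu)<\beta<1.
\]
Then $f$ has type $(\mu,\beta_+)$, where $\beta_+=\max(\beta,0)$.
\end{lemma}
\begin{proof}
Put $\q=\h/(\n_2+\h_4)$, and let $\fa$ be the image of $\n$. This is an abelian ideal containing $\q_2$, and $\q=E\oplus\fa$. In this proof we compose $F$ with the projection to $\exp\q$.

\emph{Step 1: a linear equation.} Fix $y\in P$ and put $f_y=f-f(y)$. Let $\psi:P\to\exp\q$ be the homomorphism whose differential sends $v\in V$ to $\xi(v)\in E$. The maps $F\exp(-f_y)$ and $\exp(f(y))\psi$ agree modulo $\exp\fa$, so
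\[
F\exp(-f_y)=\exp(f(y))\,\psi\exp X
\]
for a smooth $X:P\to\fa$. Taking logarithmic derivatives along $v\in V$ gives
\begin{equation}\label{eq:linear}
vX+[\xi(v),X]=u(v),
\end{equation}
where
\begin{equation}\label{eq:u}
u(v)=\exp(\ad f_y)\theta(v)-vf-\tfrac12[f_y,vf]-\tfrac16[f_y,[f_y,vf]]-\xi(v).
\end{equation}

Let $e,e'\in\cE$ and $k\in\cK$, and write $A=\ad\xi(e)$ and $A'=\ad\xi(e')$. Since $\q_4=0$, and $\theta$ and $vf$ are bounded, we have
\begin{equation}\label{eq:u.bounds}
|u(v)|\ll(1+|f_y|)^2,\qquad|Au(v)|\ll1+|f_y|,\qquad|AA'u(v)|\ll1.
\end{equation}
Since $\xi(k)=0$ and $A^3=0$, equation \eqref{eq:linear} gives
\[
kX=u(k),\qquad e^3X=A^2u(e)-eAu(e)+e^2u(e).
\]

For a function $Z$ on $P$ write $Z_r(g)=Z(yD_rg)$. Then
\[
kX_r=r^\mu u(k)_r,\qquad e^3X_r=r^3A^2u(e)_r-r^2e(Au(e)_r)+re^2(u(e)_r).
\]
By \eqref{eq:u.bounds}, Proposition \ref{prop:poly} applies to $X_r$ with $R\ll r^{\mu+2\gamma}+r^3\ll r^{1+\mu+\beta}$.

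\emph{Step 2: two functions with small oscillation.} Define $U_y=Au(k)$ and $U'=AA'u(k)$. By \eqref{eq:u} we have $U'=AA'\pi_K\theta(k)$, which is bounded and independent of $y$. Equation \eqref{eq:linear} gives
\[
U_y=-keX+ku(e),\qquad U'=ke'eX-ke'u(e)+kAu(e').
\]
Let $\chi$ be supported in a fixed compact set and orthogonal to $\cP_d$. Its left-invariant derivatives have the same properties. Integrating by parts and using Step 1, we obtain
\begin{align}
\Bigl|\int(U_y)_r\chi\Bigr|&\ll(r^\beta+r^{2\gamma-\mu})\|\chi\|_{C^{d+3}}\ll r^\beta\|\chi\|_{C^{d+3}},\label{eq:U}\\
\Bigl|\int U'_r\chi\Bigr|&\ll(r^{\beta-1}+r^{2\gamma-1-\mu}+r^{\gamma-\mu})\|\chi\|_{C^{d+3}}\ll r^{\beta-1}\|\chi\|_{C^{d+3}}.\label{eq:U'}
\end{align}

\emph{Step 3: summing over scales.} Choose $\sigma\in C_c^\infty(P)$ with $\int\sigma p=p(1)$ for every $p\in\cP_d$, and put
\[
\Av_rZ(z)=\int\sigma(g)Z(zD_rg)\,dg.
\]
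The operator $\Av_r-\Av_{2r}$ has the same form, with $\sigma$ replaced by a fixed function $\chi$ orthogonal to $\cP_d$. From now on $r$ is a power of $2$, which suffices for the lemma.

By \eqref{eq:U'}, the functions $\Av_rU'$ converge uniformly as $r\to\infty$. Their derivatives along $V$ are $O(1/r)$, so the limit is constant. The uniform convergence persists for every element of the space $\Omega$ of Subsection \ref{subsec:mean}, and integrating against $\nu$ identifies the constant. Thus
\begin{equation}\label{eq:limit}
\Av_rU'\to AA'\pi_K\bar\theta(k)\qquad\text{uniformly.}
\end{equation}

Summing \eqref{eq:U} over the scales $1,2,\ldots,r/2$ gives
\begin{equation}\label{eq:small.scales}
|\Av_rU_y(y)|\ll r^{\beta_+}.
\end{equation}
Now let $y'=yD_rg_0$, with $g_0$ in a fixed compact set. For $\rho\ge r$ we have $y'=yD_\rho g_1$, where $g_1=D_{r/\rho}g_0$ has coordinates $O(r/\rho)$. Applying \eqref{eq:U} at scale $\rho$ to the test function $\chi(g_1^{-1}\,\cdot)-\chi$ shows that the values of $(\Av_\rho-\Av_{2\rho})U_y$ at $y$ and $y'$ differ by $O(r\rho^{\beta-1})$. Similarly, \eqref{eq:u.bounds} shows that the values of $\Av_\rho U_y$ at $y$ and $y'$ differ by $O(r\rho^{\gamma-1})$, which tends to zero as $\rho\to\infty$. Summing over $\rho=r,2r,\ldots$ gives
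\[
|\Av_rU_y(y')-\Av_rU_y(y)|\ll r^\beta.
\]
Combining this with \eqref{eq:small.scales}, at both $y$ and $y'$, we conclude that
\begin{equation}\label{eq:compare}
|\Av_r(U_y-U_{y'})(y')|\ll r^{\beta_+}.
\end{equation}

\emph{Step 4: recovering $f$.} Put $x=f(y')-f(y)\in E$. Since $\pi_E\theta(k)=kf$, equation \eqref{eq:u} gives
\[
U_y-U_{y'}=A[x,\pi_K\theta(k)]+\tfrac12A[x,kf].
\]
Integration by parts gives $\Av_r(kf)=O(r^{\gamma-\mu})$. The vectors $\xi(e')$ form a basis of $E$, so \eqref{eq:limit} and \eqref{eq:compare} imply that
\[
\bigl|[\xi(e),[x,\pi_K\bar\theta(k)]]\bigr|\ll r^{\beta_+}+o(1)|x|\qquad\text{as }r\to\infty,
\]
for all $e\in\cE$ and $k\in\cK$. The vectors $\pi_K\bar\theta(k)$ span $K$, by Lemmas \ref{lem:mean} and \ref{lem:limit}. By \eqref{eq:nd}, the maximum of the left-hand side over $e$ and $k$ is therefore a norm of $x$. Hence $|x|\ll r^{\beta_+}$ for large $r$. For bounded $r$ the same holds because $f$ is Lipschitz.
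\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
Call $\mu>1$ \emph{good} if $f$ has type $(\mu,\gamma)$ for some $\gamma<1$. By Proposition \ref{prop:linear} and (F1), every $\mu$ sufficiently close to $1$ is good.

Let $\mu$ be good, and let $\gamma_*$ be the infimum of those $\gamma\ge0$ for which $f$ has type $(\mu,\gamma)$. Lemma \ref{lem:improve} gives $\gamma_*\le\max(2\gamma_*-1,2-\mu,0)$. Since $\gamma_*<1$, this means that $\gamma_*\le\max(2-\mu,0)$.

By (F1), type $(\mu,\gamma)$ implies type $(\mu^2,\mu\gamma)$. As $\mu(2-\mu)<1$, it follows that $\mu^2$ is good. Hence some $\mu>2$ is good, and for this $\mu$ we may take $\gamma<1/2$. Lemma \ref{lem:improve} now applies with $\beta<0$, and shows that $f$ has type $(\mu,0)$. In other words, $f$ is bounded.
\end{proof}

\section{Proof of the main theorems: averaging over the two-step subgroup}\label{sec:conclusion}

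It remains to turn Proposition \ref{prop:bounded} into an algebraic statement. The following result does not use admissibility.

\begin{prop}\label{prop:hom}
Let $F:G\to H$ be a tame quasi-isometry and let $\n\supset\h_2$ be an ideal. Suppose that $F$ is a homomorphism modulo $N$. Then this homomorphism lifts to a surjective homomorphism $G\to H/N_3$.
\end{prop}

The proof follows the approach of Shalom \cite{shalom} and Sauer \cite{sauer}, but with non-trivial coefficients. We need the corresponding form of Blanc's vanishing theorem \cite{blanc}.

\begin{lemma}\label{lem:vanishing}
Let $\cH$ be a unitary representation of $G$ without non-zero invariant vectors, and let $\cH^\infty$ be its space of smooth vectors. Let $W$ be a finite-dimensional module on which $\g$ acts nilpotently. Then every cocycle $\zeta:\g\to\cH^\infty\otimes W$ is a norm limit of coboundaries of elements of $\cH^\infty\otimes W$.
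\end{lemma}
\begin{proof}
Choose a basis $z_1,\ldots,z_n$ of $\g$ in which each $z_i$ is central modulo the span of its predecessors. Let $\cH_i$ consist of the vectors that are invariant under $z_1,\ldots,z_{i-1}$ and orthogonal to those invariant under $z_1,\ldots,z_i$. Then $\cH=\bigoplus_i\cH_i$ as representations.

On $\cH_i$ the group $\exp(\R z_i)$ commutes with $G$ and fixes no non-zero vector. The spectral subspaces on which $\eps\le|z_i|\le1/\eps$ are therefore $G$-invariant and have dense union in $\cH_i$. It suffices to show that the projection of $\zeta$ to one of them is a coboundary.

On cochains with values in this subspace, Cartan's operator $\mathcal L=d\iota_{z_i}+\iota_{z_i}d$ is the sum of the invertible operator $z_i$ and a nilpotent operator commuting with it. So $\mathcal L$ is invertible on smooth cochains and commutes with $d$, and every cocycle $\zeta$ equals $d(\mathcal L^{-1}\iota_{z_i}\zeta)$.
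\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hom}]
Define $\Omega$, $\nu$ and $\bar\theta$ as in Subsection \ref{subsec:mean}, and work modulo $\n_3$. For $a\in\g$, regard $\theta(a)$ as a function on $\Omega$ by evaluating at the identity. Its components are smooth vectors of $L^2(\nu)$, and the Maurer--Cartan equation reads
\begin{equation}\label{eq:mc}
a\theta(b)-b\theta(a)-\theta([a,b])+[\theta(a),\theta(b)]=0.
\end{equation}
Since $\theta$ is constant modulo $\n$, the difference $\zeta=\theta-\bar\theta$ takes values in $\n$, and it has mean zero. Derivatives also have mean zero, so integrating \eqref{eq:mc} gives
\begin{equation}\label{eq:defect}
\bar\theta([a,b])=[\bar\theta(a),\bar\theta(b)]+\int[\zeta(a),\zeta(b)]\,d\nu.
\end{equation}

The last term lies in $\n_2$, which centralises $\n$. Hence $a\cdot w=[\bar\theta(a),w]$ defines a nilpotent action of $\g$ on $\n$ by derivations. For $\n$-valued functions on $\Omega$ put $\nabla_aw=aw+a\cdot w$. Equations \eqref{eq:mc} and \eqref{eq:defect} show that $\nabla_a\zeta(b)-\nabla_b\zeta(a)=\zeta([a,b])$ modulo $\n_2$.

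By ergodicity, Lemma \ref{lem:vanishing} applies to the functions of mean zero in $L^2(\nu)$, with $W=\n/\n_2$. Taking real parts, we obtain smooth $w_j:\Omega\to\n/\n_2$ such that $\nabla_aw_j\to\zeta(a)$ in $L^2$, modulo $\n_2$. Define $\tau_j:\g\to\n_2$ by $\tau_j(a)=\frac12\int[w_j,\zeta(a)]\,d\nu$. The Leibniz rule gives
\begin{align*}
a\cdot\tau_j(b)-b\cdot\tau_j(a)-\tau_j([a,b])&=\frac12\int\bigl([\nabla_aw_j,\zeta(b)]-[\nabla_bw_j,\zeta(a)]\bigr)\,d\nu\\
&\longrightarrow\int[\zeta(a),\zeta(b)]\,d\nu.
\end{align*}

The left-hand sides range over a linear subspace of the finite-dimensional space $\Hom(\Lambda^2\g,\n_2)$, and this subspace is closed. Hence the limit equals $a\cdot\tau(b)-b\cdot\tau(a)-\tau([a,b])$ for some linear $\tau:\g\to\n_2$. Equation \eqref{eq:defect} now says that $\bar\theta+\tau$ is a homomorphism. By Lemma \ref{lem:mean} it is surjective on abelianisations, and so it is surjective.
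\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
The first assertion is Proposition \ref{prop:bounded}, the homomorphism being $\xi\pi$. The map $F\exp(-f)$ is then a tame quasi-isometry that equals $\xi\pi$ modulo $N$. Proposition \ref{prop:hom} gives a surjection $G\to H/N_3$. It sends $M$ into $N/N_3$, and so it factors through $G/M_3$.

Modulo $M$, the quasi-inverse $F'$ is at bounded distance from the homomorphism $(\xi|_E)^{-1}\pi_E$. The same argument therefore gives a surjection $H/N_3\to G/M_3$. The two quotients have the same dimension, and both surjections are isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
If $G$ is quasi-isometric to $H$ and $\n_3=0$, then Theorem \ref{thm:bounded} gives a surjection $G\to H$. It is an isomorphism, since $\dim G=\dim H$ by Pansu's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim.one}]
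Let $\n$ be a two-step ideal of codimension one, so that $\n\supset\h_2$, and let $D=\ad x$ with $x\notin\n$. By Theorem \ref{thm:rigid} and Definition \ref{def:adm}\,(b) with $c=2$, it suffices to show that $D^2\n\not\subset\n_2$.

Suppose that $D^2\n\subset\n_2$. Since $\h_2=D\n+\n_2$, we have $\h_3\subset\n_2$. Since $\n_2$ is central in $\n$, it follows that $\h_6\subset D^3\n_2$. For $a,b\in\n$, every term of $D^3[a,b]=\sum_i\binom3i[D^ia,D^{3-i}b]$ has an entry in $\n_2$, and so vanishes. Thus $\h_6=0$, contrary to hypothesis.
\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

\subsection{Central extensions and retracts}
We use the following observation. In the Lie algebra of $J^k(\R^n)$ with $k\ge3$, the ideal $\Pol_k$ is abelian and the fifth term of the lower central series is $\Pol_{k-4}$, where $\Pol_{-1}=0$. On the other hand, $(\ad x)^3\Pol_k=\Pol_{k-3}$ for every $x\notin\Pol_k$. So $\Pol_k$ satisfies Definition \ref{def:adm}\,(a) with $c=2$.

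\begin{proof}[Proof of Corollary \ref{cor:central}]
Let $H$ be a central extension of $J$. Let $\n$ be the preimage in $\h$ of the sum of the vector factor and the spaces of polynomials. Then $\n\supset\h_2$, and $\n$ is two-step because $\n_2$ is central. Every $x\notin\n$ has image outside $\Pol_k$ in one of the jet factors, and projecting to that factor shows that $(\ad x)^3\n\not\subset\n_2+\h_5$. Theorem \ref{thm:rigid} therefore applies.

A central product as in the second assertion is a central extension of the product of a vector group and the groups $L_{p-1}=J^{p-3}(\R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:retract}]
Let $Q$ be a non-trivial group whose commutator subgroup is two-step, and identify $Q/Q_2$ with $\R^n$. Then $Q$ is a retract of $H=Q\ltimes\Pol_3(\R^n)$. The ideal $\n=\q_2\oplus\Pol_3$ is two-step and contains $\h_2$, and projecting to $J^3(\R^n)$ shows that it is admissible.
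\end{proof}

\subsection{Finitely generated groups}
\begin{proof}[Proof of Corollary \ref{cor:lattice}]
A finitely generated group quasi-isometric to $H$ has polynomial growth. By Gromov's theorem \cite{gromov} it has a torsion-free nilpotent subgroup of finite index, and by Mal'cev's theorem \cite{malcev} this subgroup is a cocompact lattice in a nilpotent Lie group $G$. Then $G$ is quasi-isometric to $H$, and hence isomorphic to it.
\end{proof}

\end{document}
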